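# The CR positive mass theorem and convergence of the CR Yamabe flow in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the CR Yamabe flow converges from arbitrary initial data on every closed embeddable strictly pseudoconvex CR manifold. This includes all closed strictly pseudoconvex CR manifolds of dimension at least five. We also prove the CR positive mass theorem for the Green's function, with rigidity, in every dimension and without spin or sphericity assumptions. Both results follow from a sharp bound on the total Webster curvature of contact forms obtained from a complex Monge–Ampère equation on the Stein filling.

## 1. Introduction

Let $M$ be a smooth, closed, connected, strictly pseudoconvex CR manifold of dimension $2n+1$. Put
$$m=n+1,\qquad p=1+\tfrac2n,\qquad q=2+\tfrac2n .$$
A contact form $\theta$ has volume form $dv=\theta\wedge d\theta^n$, Webster curvature $R$, and conformal sub-Laplacian $L=-q\Delta_b+R$. The CR Yamabe constant is
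$$Y(M)=\inf_\theta\ \mathrm{Vol}(\theta)^{-n/m}\int_MR\,dv .$$
For the standard sphere it equals $Y_*=2\pi nm$ [JL2].

We call $M$ *embeddable* if it admits a CR embedding in some $\mathbb C^N$. This is automatic for $n\ge2$ [BdM]. The CR Yamabe flow is $\partial_t\theta=-(R-\bar R)\theta$, where $\bar R$ is the average of $R$.

### Previous results

*Positive mass.* In dimension three, Cheng, Malchiodi and Yang [CMY1] proved the positive mass theorem when the CR Paneitz operator is nonnegative. Takeuchi [Ta] showed that embeddability implies this condition. For spherical manifolds, Cheng, Chiu and Yang [CCY] treated $n\geq3$, and also $n=2$ under an extra integrability hypothesis. Cheng and Chiu [CC] treated spherical spin manifolds with $n=2$. The 2026 survey [Ch] lists even the spherical five-dimensional case as incomplete.

*The flow.* Convergence is known when $Y(M)\le0$ [Zh, SW]. When $Y(M)>0$, the flow exists for all time [Ho]. Ho, Sheng and Wang [HSW] proved convergence in the three-dimensional and spherical cases covered by the positive mass theorems.

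*Embeddability is needed.* Non-embeddable Rossi spheres near the standard sphere have negative mass [CMY2], and the flow on them can diverge [APH].

*Prescribed curvature.* Ho, Ngô and Zhang [HNZ] used the positive mass theorem to prescribe sign-changing Webster curvature in dimension three, and asked about higher dimensions.

### New results

**Theorem A.** *Let $M$ be embeddable, with $Y(M)>0$. For every initial contact form, the CR Yamabe flow converges smoothly to a contact form of constant Webster curvature.*

Together with [Zh, SW], this shows that the flow always converges in dimension at least five.

We next define the mass. Let $d^c=\frac i2(\bar\partial-\partial)$, so that $dd^c=i\partial\bar\partial$. The Heisenberg group $\mathbb H$ is the boundary of
$$\mathcal U=\{(z,w)\in\mathbb C^n\times\mathbb C:\operatorname{Im}w>|z|^2\},$$
with contact form $\theta_{\mathbb H}=d^c(|z|^2-\operatorname{Im}w)$. Let $X_1,\dots,X_{2n}$ be a left-invariant orthonormal horizontal frame. Put $\rho=|w|^{1/2}$ and $\Gamma=\rho^{-2n}$.

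An *admissible chart* at $a\in M$ is a local contactomorphism $(M,a)\to(\mathbb H,0)$ in which
$$J-J_{\mathbb H}=O(\rho^{n+1})$$
in the frame $X_i$. This corresponds to the usual decay rate $>(d-2)/2$ for the ADM mass in dimension $d$. Nothing is assumed away from $a$.

Choose $\theta$ equal to $\theta_{\mathbb H}$ near $a$, and write the inverse Levi metric as $g^{ij}=\delta^{ij}+h^{ij}$. If $Y(M)>0$, let $G$ be the Green's function of $L$ with pole $a$, normalized by $G/\Gamma\to1$. In analogy with the flux integral of [Br2], define
$$\mathfrak m=\lim_{r\to0}\int_{\rho=r}\Big[q\,g^{ij}(\Gamma X_jG-GX_j\Gamma)+p\,\Gamma h^{ij}X_j\Gamma+\tfrac12\Gamma^2X_jh^{ij}\Big]\,X_i\lrcorner\, dv .\tag{1.1}$$
The sphere is oriented as the boundary of $\{\rho<r\}$.

If $h=O(\rho^{2n+1})$, then $G=\Gamma+A_a+o(1)$ and $\mathfrak m$ is a positive dimensional multiple of $A_a$ (see §6). Such a chart exists, for example, if $M$ is spherical near $a$. So (1.1) extends the Green's function mass of [CMY1, CCY, CC].

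**Theorem B.** *Let $M$ be embeddable, with $Y(M)>0$. In every admissible chart the limit (1.1) exists and $\mathfrak m\ge0$. Equality holds if and only if $M$ is CR equivalent to the standard sphere. If $\mathfrak m>0$, then $Y(M)<Y_*$.*

**Corollary C.** *If $n\ge2$ and $M$ is not the standard sphere, then $Y(M)<Y_*$. In particular, the CR Yamabe functional has a minimizer on every $M$ of dimension at least five.*

Indeed, the non-spherical case is [JL3], the case $Y(M)\le0$ is trivial, and Theorem B covers the rest. Minimizers then exist by [JL1, JL2]. The case that remained open was that of spherical non-spin five-manifolds.

**Corollary D.** *There is $c(n)>0$ with the following property. In the setting of Theorem B, let $f\in C^\infty(M)$ satisfy $f(a)=\max f>0$ and*
$$\limsup_{\rho\to0}\rho^{-2n}(f(a)-f)<c(n)\,\mathfrak m\,f(a).$$
*Then $f$ is the Webster curvature of a contact form on $M$.*

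This is a counterpart of [HNZ, Theorem 1.1] in all dimensions.

### The main tool

An embeddable $M$ has a Stein filling in the following sense [HL, Oh, Le]. There are an $m$-dimensional Stein space $Z\subset\mathbb C^N$ with finite singular set $S$, and a smooth strictly plurisubharmonic function $\psi_0$ on $Z$, such that
$$S\subset X:=\{\psi_0<0\}\Subset Z,\qquad M=\{\psi_0=0\},\qquad d\psi_0\ne0\text{ on }M .$$
We write $\zeta$ for the coordinate of $\mathbb C^N$.

**Theorem E.** *For every $x\in X\setminus S$ there are contact forms $\theta_j$ on $M$ such that*
$$\limsup_j\int_MR_{\theta_j}\,dv_{\theta_j}\le nm(2\pi)^m,\qquad \int_MF\,dv_{\theta_j}\to(2\pi)^mF(x)$$
*for every $F$ holomorphic near $\bar X$.*

Taking $F=1$ shows that the Yamabe quotients of the $\theta_j$ are at most $Y_*+o(1)$. As $x$ approaches $M$, these forms become bubbles whose center and scale are determined by $x$. They replace the test functions usually built from the positive mass theorem.

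The proof of Theorem E is suggested by the curvature of Monge–Ampère foliations [BB] and by the convexity of the K-energy [BeBe, CLP]. Comparison geometry on Poincaré–Einstein fillings [LQS] is a Riemannian analogue. Sections 4 and 5 follow Brendle's scheme [Br1].

## 2. Proof of Theorem E

Let $\omega_0=dd^c|\zeta|^2$ on $Z\setminus S$. Its Ricci form satisfies $\mathrm{Ric}\le0$, as for any complex submanifold of $\mathbb C^N$.

We use three parameters: $\delta$ is small, $T$ is large depending on $\delta$, and $\varepsilon\to0$ with $\delta,T$ fixed. Constants $C$ are independent of all three. The symbol $o(1)$ refers to $\varepsilon\to0$.

### Step 1. The Dirichlet problem

Near $o\in S$ put $t=|\zeta-o|^2$ and $\delta_o=\delta$. Near $o=x$ let $t$ be the squared norm in holomorphic coordinates centered at $x$, and put $\delta_x=1$.

For cutoffs $\chi_o$ with small disjoint supports and a large constant $K$, the function
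$$K\psi_0+2\sum_{o\in S\cup\{x\}}\chi_o\log|\zeta-o|^2$$
is strictly plurisubharmonic off the poles. Near each $o$, take its regularized maximum with $\delta_o(\log t+t)-C$. We obtain a smooth strictly plurisubharmonic function $\psi$ on $\bar X\setminus(S\cup\{x\})$. It is negative in $X$, equals $K\psi_0$ near $M$, and equals $\delta_o(\log t+t)-C$ near $o$.

For large $T$, the set $\Omega=\{\psi\ge-T\}$ is a compact complex manifold with boundary $M\cup\Sigma$, where
$$\Sigma=\bigcup_o\Sigma_o,\qquad\Sigma_o=\{t=t_o\},\qquad\delta_o\log(1/t_o)=T+O(1).$$
It is connected, because by the maximum principle every component meets $M$.

For small $\varepsilon$, the function $\psi$ is a smooth strictly plurisubharmonic subsolution of
$$(dd^c\varphi)^m=\varepsilon\,\omega_0^m,\qquad\varphi|_M=0,\qquad\varphi|_\Sigma=-T.\tag{2.1}$$
On a compact Hermitian manifold with boundary, such a subsolution implies the existence of a strictly plurisubharmonic solution, smooth up to the boundary [GL, Theorem 1.1]. The solution satisfies $\psi\le\varphi\le0$.

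The Kähler form $\omega=dd^c\varphi$ has the same Ricci form as $\omega_0$. Put $\theta=d^c\varphi$, and orient both $M$ and $\Sigma$ by $dv=\theta\wedge d\theta^n$. Then $\partial\Omega=M-\Sigma$.

### Step 2. Boundary estimates

Write $d\varphi=\alpha\,d\psi_0$ along $M$ and $d\varphi=\alpha\,d\log t$ along $\Sigma$. We claim that
$$0<c(\delta,T)\le\alpha\le K\ \text{ on }M,\qquad1\le\alpha\le1+\tfrac CT\ \text{ on }\Sigma_x,\qquad\delta\le\alpha\le C\delta\ \text{ on }\Sigma_o\ (o\in S).\tag{2.2}$$

The inequality $\varphi\ge\psi$ gives the upper bound on $M$ and the lower bounds on $\Sigma$. The function $\varphi$ lies below the $\omega_0$-harmonic function with the same boundary values. So Hopf's lemma gives the lower bound on $M$.

For the remaining bounds, note that $\varphi-\beta$ has no interior local maximum if $dd^c\beta$ is nowhere positive definite. Fix a small $t_*>0$. On $\{t_x\le t\le t_*\}$ this gives
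$$\varphi+T\le T\,\frac{\log(t/t_x)}{\log(t_*/t_x)},$$
which proves the bound on $\Sigma_x$.

Near $o\in S$ we use two standard facts about an isolated singularity. First, a generic orthogonal projection $\pi:\mathbb C^N\to\mathbb C^m$ satisfies $ct\le s\le t$ on $Z$ near $o$, where $s=|\pi(\zeta-o)|^2$. Second, $|\partial t|_{\omega_0}^2/t\to1$ at $o$, by Whitney's condition (b).

The form $dd^c\log s$ is degenerate. Hence
$$\varphi+T\le T\,\frac{\log(s/ct_o)}{\log(t_*/ct_o)}\qquad\text{on }\{t\ge t_o,\ s\le t_*\}.$$
In particular $\varphi+T\le C\delta$ on $\{t=4t_o\}$. By the second fact, $dd^c(-1/t)$ has a negative eigenvalue near $o$. Hence $\varphi+T\le\frac43C\delta(1-t_o/t)$ on $\{t_o\le t\le4t_o\}$. This proves (2.2).

Next,
$$\int_{\Sigma_o}d^c\log t\wedge(dd^c\log t)^n=t_o^{-m}\int_{\{t<t_o\}}(dd^ct)^m .$$
This equals $(2\pi)^m$ for $o=x$. For $o\in S$ it is bounded, by Lelong's monotonicity theorem. Therefore
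$$\mathrm{Vol}(\Sigma_x)=(2\pi)^m+O(1/T),\qquad\mathrm{Vol}(\Sigma_o)\le C\delta^m\quad(o\in S).\tag{2.3}$$

Let $f=|\partial\varphi|_\omega^2$. On $\partial\Omega$ put $\sigma=\log(\varepsilon f)$, so that
$$e^\sigma\omega_0^m=f\omega^m=m\,d\varphi\wedge d^c\varphi\wedge\omega^n .$$
Along the boundary, the last expression is $\alpha^{m+1}$ times the corresponding expression for $\psi_0$ or $\log t$. So (2.2) gives
$$f\ge c(\delta,T)/\varepsilon\qquad\text{on }\partial\Omega.\tag{2.4}$$
It also gives $\sigma\le m\log(1/t_o)+C$ on $\Sigma_o$. On $M$ we have $\int_M\sigma\,dv\ge-C$, because $\alpha^m\log\alpha$ is bounded below. With (2.3), this yields
$$\frac1T\Big(\int_\Sigma\sigma\,dv-\int_M\sigma\,dv\Big)\le m(2\pi)^m+\frac CT+C\delta^n.\tag{2.5}$$

### Step 3. A Bochner inequality

Choose a smooth function $k:[0,\infty)\to(0,1]$ with
$$k'\le0,\qquad (sk(s))'\ge0,\qquad k(s)=1/s\ \text{ for }s\ge2 .$$
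For example, let $1/k$ be a convex smoothing of $\max(1,s)$. Note that $sk(s)\le1$. Define
$$\gamma=k(f)\,d^c(f-2\varphi).$$

In a unitary frame for $\omega$ we have $\varphi_{i\bar j}=\delta_{ij}$. Let $D=(\varphi_{ij})$ be the $(2,0)$ part of the covariant Hessian, and let $\eta_j=\sum_i\varphi_{ij}\varphi_{\bar i}$. With $\Delta=\operatorname{tr}_\omega dd^c$,
$$\partial f=\eta+\partial\varphi,\qquad|\eta|^2\le f|D|^2,\qquad\Delta f=|D|^2+m+\mathrm{Ric}(\partial\varphi,\partial\varphi).$$
It follows that
$$\begin{aligned}m\,\frac{d\gamma\wedge\omega^n}{\omega^m}&=k\big(|D|^2-m+\mathrm{Ric}(\partial\varphi,\partial\varphi)\big)+k'\big(|\eta|^2-f\big)\\&\ge(k+fk')|D|^2-m+\operatorname{tr}_\omega\mathrm{Ric}.\end{aligned}$$
Here we used $\mathrm{Ric}\le0$ and $fk\le1$. Thus
$$d\gamma\wedge\omega^n\ge\mathrm{Ric}\wedge\omega^n-\omega^m.\tag{2.6}$$

### Step 4. Integration

Multiply (2.6) by $\varphi+T\in[0,T]$ and integrate. We have $\int_\Omega\omega^m=O(\varepsilon)$. Also $\mathrm{Ric}\wedge\omega^n\le0$ on $\Omega$, and $\mathrm{Ric}\wedge\theta\wedge d\theta^{n-1}\le0$ on $\Sigma$. By Stokes' theorem,
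$$\int_\Omega(\varphi+T)\,d\gamma\wedge\omega^n\ge T\int_\Omega\mathrm{Ric}\wedge\omega^n-o(1)\ge T\int_M\mathrm{Ric}\wedge\theta\wedge d\theta^{n-1}-o(1).\tag{2.7}$$

Let $\Lambda$ be the primitive of $k$ that equals $\log s$ for $s\ge2$. Then $\gamma=d^c\Lambda(f)-2k(f)\theta$. After two integrations by parts, the left side of (2.7) becomes
$$T\int_M\gamma\wedge d\theta^n-\int_{\partial\Omega}\Lambda(f)\,\theta\wedge\omega^n+\int_\Omega\Big(\Lambda(f)+\frac2mfk(f)\Big)\omega^m.\tag{2.8}$$

The last integral is $o(1)$. Indeed, $|\Lambda(f)|\le C(1+\sqrt f)$, the total mass of $\omega^m$ tends to zero, and
$$\int_\Omega f\omega^m=m\int_\Omega d\varphi\wedge d^c\varphi\wedge\omega^n\le mT\int_Mdv\le CT .$$

By (2.4), $\Lambda(f)=\sigma-\log\varepsilon$ on $\partial\Omega$. The constant $\log\varepsilon$ contributes $\log\varepsilon\int_\Omega\omega^m=o(1)$ to (2.8). Finally, $\int_M\gamma\wedge d\theta^n=\int_Md\gamma\wedge\theta\wedge d\theta^{n-1}$. So (2.7) and (2.8) give
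$$\int_M(\mathrm{Ric}-d\gamma)\wedge\theta\wedge d\theta^{n-1}\le\frac1T\Big(\int_\Sigma\sigma\,dv-\int_M\sigma\,dv\Big)+o(1).\tag{2.9}$$

The formula of Li and Luk [LL] states that the Webster Ricci form of $d^c\varphi$ on $\{\varphi=0\}$ is the restriction to the contact distribution of
$$-dd^c\log\mathcal J+m\,\frac{\det(\varphi_{i\bar j})}{\mathcal J}\,dd^c\varphi .$$
Here $\mathcal J=\det(\varphi_{i\bar j})(f-\varphi)$ is Fefferman's determinant in local holomorphic coordinates. On the contact distribution, this form equals
$$\mathrm{Ric}-dd^c\log f+\frac{n+2}f\,\omega=\mathrm{Ric}-d\gamma+\frac nf\,\omega .$$
By (2.4), the left side of (2.9) is therefore $\frac1n\int_MR\,dv+o(1)$. Using (2.5), we conclude that
$$\int_MR\,dv\le nm(2\pi)^m+C/T+C\delta^n+o(1).$$

### Step 5. The reproducing property

Let $F$ be holomorphic near $\bar X$. Then $d^cF$ is closed, and
$$dF\wedge\theta\wedge\omega^n=d(\varphi\,d^cF\wedge\omega^n).$$
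This integrates to zero over $\Omega$, since on each boundary component $\varphi$ is constant and $d^cF\wedge\omega^n$ is exact. Hence
$$\int_MF\,dv=\int_\Sigma F\,dv+\int_\Omega F\omega^m .$$
Now choose $\delta_j\to0$, then $T_j\to\infty$ sufficiently large, then $\varepsilon_j\to0$ sufficiently small. Since $\Sigma_x$ shrinks to $x$, (2.3) completes the proof. ∎

## 3. Bubbles with at most the energy of the sphere

From now on $M$ is embeddable and $Y(M)>0$. Let $\mathcal S$ be the Folland–Stein space with norm $\|u\|^2=\int uLu\,dv$. Put
$$I(u)=\frac12\|u\|^2-\frac1q\int u_+^q\,dv,\qquad I_*=\frac{Y_*^m}{2m}.$$
We use the same notation on $\mathbb H$. The functional $I$ is $C^2$, and $I''$ is uniformly continuous on bounded sets.

Both main theorems will be deduced from the following inequality.

**Theorem F.** *Let $u_\nu$ be bounded in $\mathcal S$, with $I'(u_\nu)\to0$ and $I(u_\nu)\to I_\infty$. Then there are $C$ and $\kappa\in(0,1]$ such that, along a subsequence,*
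$$I(u_\nu)\le I_\infty+C\|I'(u_\nu)\|^{1+\kappa}.$$
*If $u_\nu\rightharpoonup0$, one can take $\kappa=1$.*

By conformal covariance, this statement does not depend on the background contact form. In §§3–4 we use $\theta_0=d^c\psi_0$.

### Standard facts

A *scale* is a sequence $(a_\nu,\lambda_\nu)$ with $a_\nu$ convergent in $M$ and $0<\lambda_\nu\to0$. Take Darboux charts for $\theta_0$ centered at $a_\nu$, with $J=J_{\mathbb H}$ at the center and depending smoothly on the center. Composing with Heisenberg dilations gives maps $\Phi_\nu$, defined on domains exhausting $\mathbb H$, with
$$\Phi_\nu^*\theta_0=\lambda_\nu^2\theta_{\mathbb H},\qquad\Phi_\nu^*J\to J_{\mathbb H}.$$

The *rescaling* of $u_\nu$ is $\lambda_\nu^nu_\nu\circ\Phi_\nu$. We say that $u_\nu$ has *profile* $u$ if its rescalings converge locally weakly to $u$ and $\|u_\nu\|\to\|u\|$. Two sequences with the same profile at the same scale differ by $o(1)$ in $\mathcal S$.

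**(B1)** [JL2] The positive finite-energy solutions of $LB=B^p$ on $\mathbb H$ form a family $B_y$, $y\in\mathcal U$. They are obtained from $B_{(0,i)}=c_0|w+i|^{-n}$ by translations and dilations. Their multiples are the extremals of $\|u\|^2\ge Y_*\|u\|_q^2$, and $\|B_y\|^2=\int B_y^q=Y_*^m$.

**(B2)** [MU] The form $I''(B_y)$ has negative eigenspace $\mathbb RB_y$. Its kernel is the $2m$-dimensional span of the $y$-derivatives of $B_y$. It is coercive on the orthogonal complement of these two spaces.

**(B3)** ([HSW, Theorem 5.1], [HNZ, Theorem 5.1]) A sequence as in Theorem F has a subsequence with
$$u_\nu=u_\infty+\sum_{i=1}^kb_\nu^i+o(1)\ \text{ in }\mathcal S,\qquad I_\infty=I(u_\infty)+kI_* .$$
Here $u_\infty$ is zero or a smooth positive solution of $Lu=u^p$. Each $b^i_\nu$ has a profile $B_{y^i}$ at a scale $(a^i_\nu,\lambda_\nu^i)$. The scales separate:
$$\frac{\lambda^i_\nu}{\lambda^j_\nu}+\frac{\lambda^j_\nu}{\lambda^i_\nu}+\frac{d(a^i_\nu,a^j_\nu)^2}{\lambda^i_\nu\lambda^j_\nu}\to\infty\qquad(i\ne j).$$
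In particular, sequences with profiles at different scales are asymptotically orthogonal. The cited statements assume $u_\nu\ge0$. This is no restriction, because $\|(u_\nu)_-\|\le\|I'(u_\nu)\|$.

### Holomorphic coordinates at a scale

**Lemma 1.** *Given a scale, for large $\nu$ there are holomorphic functions $(z_\nu,w_\nu)$ near $\bar X$, which are coordinates on $Z$ centered at $a_\nu$, with the following properties.*

1. *On $\bar X$, $\operatorname{Im}w_\nu\ge0$ and $|z_\nu|^2\le C|\zeta-a_\nu|^2\le C'|w_\nu|$.*
2. *In the coordinates $(z_\nu/\lambda_\nu,w_\nu/\lambda_\nu^2)$, the domain $X$ converges locally to $\mathcal U$, and $\Phi_\nu$ converges locally uniformly to the inclusion of $\mathbb H$.*

*Proof.* This is the classical construction of peak functions. Let $a=\lim a_\nu$. For $a'\in M$ near $a$, let $\ell_{a'}$ be the Levi polynomial of $\psi_0$ at $a'$, normalized so that
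$$\psi_0=\operatorname{Re}\ell_{a'}+\mathrm{Levi}(\zeta-a')+O(|\zeta-a'|^3).$$
For some $r>0$ we have $\operatorname{Re}\ell_{a'}\le\psi_0-c|\zeta-a'|^2$ on $\{|\zeta-a'|<2r\}$.

Take a small Stein neighborhood $X'$ of $\bar X$ and a small ball $\mathcal P$ of quadratic polynomials around $\ell_a$. Then no $\ell\in\mathcal P$ vanishes on $X'\cap\{r/2<|\zeta-a|<r\}$. By Cartan's Theorem B on $X'\times\mathcal P$, there is a meromorphic function $g(\zeta,\ell)$ such that $g$ is holomorphic for $|\zeta-a|>r/2$ and $g-1/\ell$ is holomorphic for $|\zeta-a|<r$.

After subtracting a constant, $\operatorname{Re}g(\cdot,\ell_{a_\nu})\le-1$ on $\bar X\setminus\{a_\nu\}$. Put $w_\nu=-i/g(\cdot,\ell_{a_\nu})$. Near $a_\nu$ we then have $w_\nu=-i\ell_{a_\nu}+O(|\ell_{a_\nu}|^2)$. Let $z_\nu$ be affine functions with bounded coefficients, vanishing at $a_\nu$, whose differentials on the contact plane agree with those of the Darboux coordinates $z$.

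Property 1 follows. Moreover $\psi_0=|z_\nu|^2-\operatorname{Im}w_\nu$ up to terms of weight at least three, where $z$ has weight one and $w$ has weight two. In the Darboux chart, the weight-two part of $w_\nu|_M$ is a CR polynomial on $\mathbb H$ with imaginary part $|z|^2$, so it equals $w$. This gives property 2. ∎

**Proposition 2.** *Fix a scale and $y_0\in\mathcal U$. There are a closed ball $\mathcal N\subset\mathcal U$ centered at $y_0$ and, for large $\nu$, continuous maps $V_\nu:\mathcal N\to\mathcal S$ with the following properties. If $y_\nu\to y$ in $\mathcal N$, then $V=V_\nu(y_\nu)$ has profile $B_y$, and for large $\nu$*
$$V\ge0,\qquad LV=K_\nu V^p\ \text{ with }\|K_\nu-1\|_\infty\to0,\qquad\sup_{\alpha>0}I(\alpha V)\le I_* .$$

*Proof.* **The constraint.** Put
$$F(z,w)=\frac{(z,1)}{w+i},\qquad F_\nu=F(z_\nu/\lambda_\nu,\,w_\nu/\lambda_\nu^2).$$
By Lemma 1, the $F_\nu$ are holomorphic near $\bar X$ and uniformly bounded on $\bar X$. Define maps with values in $\mathbb R\times\mathbb C^m$ by
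$$\Psi_\nu(u)=\int_M(1,F_\nu)\,u_+^q\,dv,\qquad\Psi(u)=\int_{\mathbb H}(1,F)\,u_+^q\,dv .$$

The measure $Y_*^{-m}B_y^q\,dv$ is the image of normalized spherical measure under a Cayley transform sending $0$ to $y$. By the mean value property,
$$\Psi(\alpha B_y)=\alpha^qY_*^m\,(1,F(y)).\tag{3.1}$$
The map $F$ is injective on $\overline{\mathcal U}$, and (3.1) is a local diffeomorphism in $(\alpha,y)$.

**Constrained minimization.** Let $b_\nu$ have profile $B=B_{y_0}$. Then $I'(b_\nu)\to0$. By (3.1), the maps $\Psi_\nu'(b_\nu)$ have uniformly bounded right inverses.

We claim that $I''(b_\nu)$ is uniformly coercive on $\ker\Psi_\nu'(b_\nu)$. Otherwise, take a weak limit of rescalings of unit vectors in these kernels. We obtain $v$ with
$$\|v\|^2\le1\le p\int B^{p-1}v^2,\qquad\Psi'(B)v=0 .$$
In particular $v\ne0$ and $v\perp B$. By (B2), $v$ is tangent to the family $B_y$. This contradicts (3.1).

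Let $\Pi_\nu$ be the orthogonal projection onto $\ker\Psi'_\nu(b_\nu)$. By the inverse function theorem,
$$u\mapsto(\tau,\xi)=(\Psi_\nu(u),\Pi_\nu(u-b_\nu))$$
is a coordinate system on a ball of fixed size around $b_\nu$. It and its inverse have uniform $C^2$ bounds. Since $I'(b_\nu)\to0$, there is $r>0$ such that, for large $\nu$, the functional $I$ is uniformly strongly convex in $\xi$ on
$$\{|\tau-\Psi(B)|\le r,\ \|\xi\|\le r\}.$$

Choose $\mathcal N$ so small that sequences with profile $B_y$, $y\in\mathcal N$, eventually lie in this set with $r/2$ in place of $r$. Let $V_\nu(y)$ be the unique minimizer of $I$ on $\{\tau=\Psi(B_y),\ \|\xi\|\le r\}$. It depends continuously on $y$.

Let $y_\nu\to y$. Along any sequence with profile $B_y$ we have $I'\to0$ and $\tau\to\Psi(B_y)$. By strong convexity, $V=V_\nu(y_\nu)$ is within $o(1)$ of such a sequence. So $V$ has profile $B_y$ and is an interior minimizer.

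Thus $I'(V)=\mu_\nu\cdot\Psi_\nu'(V)$, and the multipliers $\mu_\nu$ tend to zero because $I'(V)\to0$. This says that $LV=K_\nu V_+^p$, where $K_\nu=1+q\,\mu_\nu\cdot(1,F_\nu)\to1$ uniformly. Testing with $V_-$ gives $V\ge0$.

**The energy bound.** We have $\int V^q=Y_*^m$. It suffices to prove $I(V)\le I_*$, for then $\|V\|^2\le Y_*^m$ and $I(\alpha V)\le(\alpha^2/2-\alpha^q/q)Y_*^m\le I_*$.

Suppose instead that $\epsilon_\nu=I(V)-I_*>0$ along a subsequence. Note that $\epsilon_\nu\to0$. Let $x_\nu\in X$ be the point with rescaled coordinates $y_\nu$. Apply Theorem E at $x_\nu$, taking $j$ sufficiently large for each $\nu$, and normalize the conformal factor. We obtain $u_\nu>0$ with
$$\int u_\nu^q=Y_*^m,\qquad I(u_\nu)\le I_*+o(\epsilon_\nu),\qquad\Psi_\nu(u_\nu)=\Psi(B_{y_\nu})+o(\epsilon_\nu).\tag{3.2}$$
We can also arrange that the probability measure $Y_*^{-m}u_\nu^q\,dv$ reproduces, within $1/\nu$, the values at $x_\nu$ of the holomorphic functions
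$$h_l=\frac{w_\nu}{w_\nu+il\lambda_\nu^2},\qquad l=1,\dots,\nu .$$

We claim that $u_\nu$ has profile $B_y$. On $M$ we have $\operatorname{Re}h_l\ge0$, and $\operatorname{Re}h_l\ge\frac14$ where $|w_\nu|\ge l\lambda_\nu^2$. Also $|h_l(x_\nu)|\le C/l$. Hence the rescaled measures $u_\nu^q\,dv$ are tight on $\mathbb H$. In particular $u_\nu\to0$ in $L^2(M)$.

By Lions' concentration–compactness lemma, a subsequence of these measures converges to $u^q\,dv+\sum_j m_j\delta_{\xi_j}$, where $u$ is the weak limit of the rescalings. Moreover,
$$\int u^q+\sum_jm_j=Y_*^m,\qquad\|u\|^2+Y_*\sum_jm_j^{2/q}\le\liminf\|u_\nu\|^2\le Y_*^m .$$
The sharp Sobolev inequality and the strict concavity of $s^{2/q}$ leave two possibilities. Either the limit is a single atom at some $\xi\in\mathbb H$, or there are no atoms and $u=B_{y'}$ for some $y'$.

In the first case (3.2) gives $F(\xi)=F(y)$. This is impossible, since $F$ is injective on $\overline{\mathcal U}$ and $y$ is an interior point. In the second case (3.1) gives $y'=y$, and $\|u_\nu\|\to\|B_y\|$. This proves the claim.

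So $u_\nu$ lies in our coordinate neighborhood. Keep its $\xi$-coordinate and change its $\tau$-coordinate to $\Psi(B_{y_\nu})$. By (3.2), this gives a competitor for $V$ with energy at most $I_*+o(\epsilon_\nu)$. This contradicts minimality. ∎

## 4. Proof of Theorem F

Pass to a subsequence as in (B3), and put $\epsilon=\|I'(u_\nu)\|$. We often omit the index $\nu$.

### Step 1. Approximating the weak limit

If $u_\infty=0$, put $V_0=0$ and $P=0$.

Otherwise, consider $\mathcal A=1-pL^{-1}u_\infty^{p-1}$, the self-adjoint operator representing $I''(u_\infty)$. Let $P$ be the orthogonal projection onto the sum of its nonpositive eigenspaces. The range of $P$ is finite-dimensional and consists of smooth functions, so $P$ extends to $L^1$. By the Fredholm alternative, $\mathcal A$ is invertible on $\ker P$ in $C^0$ and in every $L^s$, $1\le s<\infty$.

Apply the analytic implicit function theorem in $C^0$. For small $\xi\in\operatorname{ran}P$, it gives a positive function $W(\xi)$ near $u_\infty$ with
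$$P(W-u_\infty)=\xi,\qquad e(\xi):=W-L^{-1}W^p\in\operatorname{ran}P .$$
The function $\xi\mapsto I(W(\xi))$ is real analytic, with gradient $e(\xi)$. Put $V_0=W(P(u_\nu-u_\infty))$, and let $e$ be the corresponding gradient. Then $V_0\to u_\infty$ in $C^0\cap\mathcal S$, and $LV_0=K_0V_0^p$ with $K_0\to1$ uniformly. Łojasiewicz's inequality gives $\kappa\in(0,1]$ with
$$I(V_0)\le I(u_\infty)+C\|e\|^{1+\kappa}.\tag{4.1}$$

Let $\lambda=\max_i\lambda^i_\nu$, with $\lambda=0$ if $k=0$. We claim that
$$\|e\|\le C(\epsilon+\lambda^n).\tag{4.2}$$

Put $d=u_\nu-V_0$ and $E=(u_\nu)_+^p-V_0^p-pu_\infty^{p-1}d$. Then $Pd=0$ and
$$\nabla I(u_\nu)-e=\mathcal Ad-L^{-1}E .$$
Applying $P$ and $1-P$ gives
$$\|e\|\le C(\epsilon+\|E\|_1),\qquad\|d\|_s\le C(\epsilon+\|L^{-1}E\|_s)\quad(s=1,p).\tag{4.3}$$
For every $\eta>0$ and large $\nu$, we have $|E|\le\eta|d|+C_\eta|d|^p$. Fix $\eta$ small enough that the first term can be absorbed in (4.3).

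Define $s_0>1$ by $1/s_0=1/p+1/m$. Then $L^{-1}:L^{s_0}\to L^p$ is bounded. Let $\mathcal B$ be the union of the balls of radius $l\lambda_\nu^i$ around the $a_\nu^i$. Hölder's inequality gives
$$\big\||d|^p\big\|_{s_0}\le\|d\|_{L^q(M\setminus\mathcal B)}^{p-1}\|d\|_p+\|d\|_q^p\,\mathrm{Vol}(\mathcal B)^{1/(pq)} .$$
By (B3), the coefficient of $\|d\|_p$ is as small as we wish when $l$ is fixed large and $\nu$ is large. The last term is $O(\lambda^{n/p})$.

Hence $\|d\|_p\le C(\epsilon+\lambda^{n/p})$. Now (4.3) with $s=1$ gives $\|d\|_1+\|E\|_1\le C(\epsilon+\lambda^n)$. This proves (4.2).

### Step 2. Choosing the bubbles

Apply Proposition 2 at each scale, with center $y^i$, to obtain maps $V^i_\nu$. Let $e^{i,0},\dots,e^{i,2m}$ be $B_{y^i}$ and its $y$-derivatives. Choose sequences $e_\nu^{i,l}$ with these profiles at the $i$-th scale. For $(\alpha_i,y_i)$ near $(1,y^i)$, put
$$V_i=\alpha_iV_\nu^i(y_i),\qquad V=\sum_{i=0}^kV_i,\qquad v=u_\nu-V .$$
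The continuous maps $(\alpha_i,y_i)_i\mapsto(\langle v,e_\nu^{i,l}\rangle)_{i,l}$ converge uniformly to
$$(\alpha_i,y_i)_i\mapsto\big(\langle B_{y^i}-\alpha_iB_{y_i},e^{i,l}\rangle\big)_{i,l}.$$
The limit has a nondegenerate zero at $(1,y^i)_i$. By degree theory, we can choose parameters converging to this point such that $v\perp e_\nu^{i,l}$ for all $i,l$. With this choice, $\|v\|\to0$.

### Step 3. Removing the remainder

For large $\nu$ and all $\phi$ orthogonal to the $e_\nu^{i,l}$, we have
$$I''(u_\nu)(\phi,\phi)\ge c\|\phi\|^2-C\|P\phi\|^2.\tag{4.4}$$

Suppose not. Then there are unit vectors $\phi_\nu$, orthogonal to the $e_\nu^{i,l}$, with $P\phi_\nu\to0$ and $\limsup I''(u_\nu)(\phi_\nu,\phi_\nu)\le0$. Let $\phi^0$ be their weak limit, and let $\phi^i$ be the weak limit of their rescalings at the $i$-th scale. Separation of scales gives $\sum_{i\ge0}\|\phi^i\|^2\le1$. By (B3), (B2) and the definition of $P$,
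$$1\le p\int u_\infty^{p-1}(\phi^0)^2+\sum_{i\ge1}p\int B_{y^i}^{p-1}(\phi^i)^2\le(1-c)\sum_{i\ge0}\|\phi^i\|^2 .$$
This contradiction proves (4.4).

Put $\iota=\sum_{i\ge1}\int V_i^p$ if $u_\infty\ne0$, and $\iota=0$ otherwise. Then $\iota\to0$. Since $Pv=-\sum_{i\ge1}PV_i$, the equations for the $V_i$ give $\|Pv\|\le C\iota$. Taylor's formula at $u_\nu$ reads
$$I(V)=I(u_\nu)-I'(u_\nu)v+\tfrac12I''(u_\nu)(v,v)+o(\|v\|^2).$$
With (4.4), this yields
$$I(u_\nu)\le I(V)+C\epsilon^2+C\iota^2.\tag{4.5}$$

### Step 4. Interaction lowers the energy

By convexity, $V^p\ge V_i^p+pV_i^{p-1}(V-V_i)$. Multiplying by $V_i$ and summing gives
$$V^q\ge\sum_iV_i^q+p\sum_{i\ne j}V_i^pV_j .$$
Each $V_i$ is nonnegative and satisfies $LV_i=K_iV_i^p$ with $K_i\to1$ uniformly. Hence $\langle V_i,V_j\rangle=(1+o(1))\int V_i^pV_j$. Since $p/q>1/2$,
$$I(V)\le\sum_{i=0}^kI(V_i)-c\sum_{i\ne j}\int V_i^pV_j\le I(V_0)+kI_*-c\iota.\tag{4.6}$$

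If $u_\infty=0$, then (4.5) and (4.6) prove the theorem with $\kappa=1$.

If $u_\infty\ne0$, rescaling and Fatou's lemma give $\iota\ge c\lambda^n$. Combining (4.1), (4.2), (4.5) and (4.6),
$$I(u_\nu)\le I_\infty+C\epsilon^{1+\kappa}+C\iota^{1+\kappa}-c\iota .$$
Since $\iota\to0$, the theorem follows. ∎

## 5. Proof of Theorem A

Write $\theta(t)=u(t)^{2/n}\theta_0$, normalized to have volume one, so that $\partial_tu=-\frac n2(R-\bar R)u$. Put
$$D(t)^2=\int(R-\bar R)^2\,dv_{\theta(t)}.$$
We use the following facts, which hold whenever $Y(M)>0$ ([Ho, HSW]; see also [HNZ, Lemma 3.1, Proposition 3.11 and Lemma 4.2] with $f=1$):

* The flow exists for all time, preserves volume, and satisfies $\bar R'=-nD^2$.
* $\int|R-\bar R|^s\,dv_{\theta(t)}\to0$ for some $s>m$. In particular $D\to0$.

Thus $\bar R$ decreases to a limit $\bar R_\infty>0$. The function $\tilde u=\bar R^{n/2}u$ is bounded in $\mathcal S$ and satisfies
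$$I(\tilde u)=\frac{\bar R^m}{2m},\qquad\|I'(\tilde u)\|\le CD .$$

We claim that, for some $\kappa>0$ and all large $t$,
$$\bar R-\bar R_\infty\le D^{1+\kappa}.\tag{5.1}$$
Otherwise there are times $t_\nu\to\infty$ at which $\bar R-\bar R_\infty>D^{1+1/\nu}$. Since $D\to0$, this contradicts Theorem F for the sequence $\tilde u(t_\nu)$.

If $\bar R$ reaches $\bar R_\infty$, the flow is stationary from then on. Otherwise (5.1) gives
$$-\frac d{dt}(\bar R-\bar R_\infty)^{\kappa/(1+\kappa)}\ge cD .$$
So $\int_0^\infty D\,dt<\infty$. Since $\|\partial_tu^{q/2}\|_2=\frac m2D$, the functions $u(t)$ converge in $L^q$ to a nonzero limit $u_\infty$.

Now $Lu=(Ru^{2/n})u$, and the potential $Ru^{2/n}$ converges in $L^m$. The Brezis–Kato argument bounds $u(t)$ in every $L^l$, $l<\infty$. By Hölder's inequality, $Lu=Ru^p$ is then bounded in $L^{s'}$ for some $s'>m$. Hence $u(t)$ is bounded in a Hölder space and converges uniformly.

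The limit solves $Lu_\infty=\bar R_\infty u_\infty^p$, so it is smooth and positive. Thus $u(t)$ stays between two positive constants. Subelliptic parabolic regularity, as in [Ho, HSW], bounds all its derivatives uniformly in time. The convergence is therefore smooth. ∎

## 6. Nonnegativity of the mass

Fix an admissible chart at $a$, with $\theta=\theta_{\mathbb H}$ near $a$. Horizontal derivatives of $h$ of order $l$ are $O(\rho^{n+1-l})$.

The brackets $[X_i,X_j]$ are vertical. So the horizontal Christoffel symbols of the Tanaka–Webster connection are given by the Riemannian formula, with $X_i$ in place of $\partial_i$. The same holds for the horizontal scalar curvature $2R$, because the term $\nabla_{[X_i,X_j]}$ contributes only a trace of the torsion, which vanishes. Since $\det g=1$, we get
$$L=-qX_i\,g^{ij}X_j+R,\qquad R=-\tfrac12X_iX_jh^{ij}+Q,\qquad|Q|\le C|\nabla h|^2\le C\rho^{2n}.\tag{6.1}$$
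Here $\nabla$ denotes the flat horizontal gradient.

Let $\chi$ be a cutoff supported in the chart and equal to one near $a$. Put
$$U=\chi\Gamma,\qquad f_0=LU\ \text{ on }M\setminus\{a\}.$$
Then $f_0=O(\rho^{-n-1})$, so $f_0\in L^{q'}$, where $q'=q/p<2$. Hence $H=-L^{-1}f_0$ belongs to $\mathcal S$, and $G=U+H$.

Since $H\in L^q$, subelliptic estimates on rescaled annuli give
$$|\nabla^lH|\le C_l\,\rho^{-n-l}.\tag{6.2}$$

If $h=O(\rho^{2n+1})$, then $f_0=O(\rho^{-1})$. In that case $H$ is Hölder continuous and $\rho|\nabla H|\to0$. Formula (1.1) then reduces to a positive dimensional multiple of $A_a=H(a)$, as stated in §1.

### A renormalized energy

Put $\Gamma_\lambda=|w+i\lambda^2|^{-n}$. Then $|\nabla^l\Gamma_\lambda|\le C_l\rho^{-2n-l}$, uniformly in $\lambda\ge0$.

**Lemma 3.** *The limit $\mathcal E=\lim_{\lambda\to0}\big(\|\chi\Gamma_\lambda\|_M^2-\|\Gamma_\lambda\|_{\mathbb H}^2\big)$ exists. So does the limit (1.1), and*
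$$\mathfrak m=\|H\|^2-\mathcal E .$$

*Proof.* Put $S_{ij}(v)=qX_iv\,X_jv-\frac12X_jX_i(v^2)$. By (6.1) and integration by parts, the difference of energies is
$$\int_{\mathbb H}\Big[q\big(|\nabla(\chi\Gamma_\lambda)|^2-|\nabla\Gamma_\lambda|^2\big)+h^{ij}S_{ij}(\chi\Gamma_\lambda)+Q\chi^2\Gamma_\lambda^2\Big]dv.\tag{6.3}$$

Let $Z_\alpha$ be the standard $(1,0)$ frame of $\mathbb H$. The $(2,0)$ part of $S(v)$ is
$$pZ_\alpha v\,Z_\beta v-vZ_\alpha Z_\beta v=\tfrac n2\,v^q\,Z_\alpha Z_\beta(v^{-2/n}).$$
It vanishes for $v=\Gamma_\lambda$, because $Z_\alpha Z_\beta|w+i\lambda^2|^2=0$. So only the $J_{\mathbb H}$-invariant part of $h$ pairs with $S(\Gamma_\lambda)$. That part is $O(|h|^2)$, because $(g^{ij})$ is a symmetric symplectic matrix.

Near the origin, the integrand of (6.3) is therefore $O(\rho^{-2n})$, uniformly in $\lambda$. By dominated convergence, $\mathcal E$ exists and equals (6.3) at $\lambda=0$.

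Let $M_r=M\setminus\{\rho<r\}$ and $d\sigma_i=X_i\lrcorner\,dv$. The same integration by parts on $M_r$ gives
$$\int_{M_r}Uf_0=\mathcal E+\int_{\rho=r}\Big[p\,\Gamma h^{ij}X_j\Gamma+\tfrac12\Gamma^2X_jh^{ij}\Big]d\sigma_i+o(1).$$
Green's formula gives
$$\int_{M_r}Gf_0=q\int_{\rho=r}g^{ij}(GX_j\Gamma-\Gamma X_jG)\,d\sigma_i .$$
Subtract, and use $\int(U-G)f_0=-\int Hf_0=\|H\|^2$. ∎

### The expansion

We use a variant of Schoen's test function. Put
$$s=c_0\lambda^n,\qquad\beta=s\chi\Gamma_\lambda,\qquad u_\lambda=\beta+sH .$$
Note that $s\Gamma_\lambda=B_{(0,i\lambda^2)}$. We have $\int(1-\chi^q)(s\Gamma_\lambda)^q=O(s^q)=o(s^2)$. So Lemma 3 gives
$$I(\beta)=I_*+\tfrac12s^2\mathcal E+o(s^2).$$

The function $L(\chi\Gamma_\lambda)-\chi L_{\mathbb H}\Gamma_\lambda$ is bounded by $C\rho^{-n-1}$ and tends pointwise to $f_0$. Also $(\chi-\chi^p)(s\Gamma_\lambda)^p=O(s^p)$. Therefore
$$L\beta-\beta^p=sf_0+o(s)\quad\text{in }L^{q'}.$$

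Uniformly for $\tau\in[0,1]$, the functions $\beta+\tau sH$ are bounded in $L^q$ and tend to zero in measure. Since $H\in L^q$ is fixed, $(\beta+\tau sH)_+^{p-1}H\to0$ in $L^{q'}$. Thus $I''(\beta+\tau sH)H=LH+o(1)=-f_0+o(1)$. Taylor's formula now gives
$$\|I'(u_\lambda)\|=o(s),\qquad I(u_\lambda)=I_*-\tfrac12\mathfrak m\,s^2+o(s^2).\tag{6.4}$$

Since $u_\lambda\rightharpoonup0$, Theorem F gives $I(u_\lambda)\le I_*+o(s^2)$ along a sequence $\lambda\to0$. Hence $\mathfrak m\ge0$.

Since $I'(u_\lambda)u_\lambda=o(s)$, we also have $\max_{\alpha>0}I(\alpha u_\lambda)=I(u_\lambda)+o(s^2)$. Equivalently,
$$\left(\frac{\|u_\lambda\|^2}{\|(u_\lambda)_+\|_q^2}\right)^m=Y_*^m-m\,\mathfrak m\,s^2+o(s^2).\tag{6.5}$$
So $\mathfrak m>0$ implies $Y(M)<Y_*$. In particular, $\mathfrak m=0$ in every admissible chart on the standard sphere.

*Proof of Corollary D.* Normalize $f(a)=1$, and let $\ell$ be the upper limit in the statement. The integral $\int_{\mathbb H}\rho^{2n}\Gamma_1^q$ is finite, and $s=o(s^{2/q})$. Minkowski's inequality therefore gives
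$$\int(1-f)(u_\lambda)_+^q\le\big(C(n)\ell+o(1)\big)s^2 .$$
If $c(n)$ is small enough, (6.5) yields $\inf\{\|u\|^2:\int f|u|^q=1\}<Y_*$. Since $\max f=1$, concentration–compactness shows that this infimum is attained. A multiple of a nonnegative minimizer is a smooth positive solution of $Lu=fu^p$. ∎

## 7. Rigidity

Assume $\mathfrak m=0$. The form $\hat\theta=G^{2/n}\theta$ on $M\setminus\{a\}$ has zero Webster curvature. We show that its torsion $\hat A$ vanishes, by moving $M$ inside $Z$.

### Step 1. A holomorphic vector field near $a$

The functions $z,w$ of the admissible chart satisfy $\bar\partial_bz=O(\rho^{n+1})$ and $\bar\partial_bw=O(\rho^{n+2})$. Hence there are holomorphic coordinates $(z',w')$ on $Z$ near $a$ such that, on $M$,
$$z'=z+O(\rho^{n+2}),\qquad w'=w+O(\rho^{n+3}).$$

To see this, start with holomorphic coordinates having the same differentials at $a$ as $(z,w)$. If an error has weight below the stated order, its lowest-weight Taylor term is a CR polynomial on $\mathbb H$. That term is a holomorphic polynomial in $(z,w)$, so it can be removed by a polynomial change of $(z',w')$. Repeat finitely many times.

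Let
$$W=2w'\big(z'\cdot\partial_{z'}+w'\partial_{w'}\big).$$
Identify $T^{1,0}Z|_M$ with $\mathbb CTM/T^{0,1}M$, so that $\theta(W)$ is defined. Since $\theta=\frac12dw-i\bar z\cdot dz$, we have
$$\theta=\big(\tfrac12+O(\rho^{n+1})\big)dw'+\big(-i\bar z+O(\rho^{n+2})\big)\cdot dz'.$$
Therefore $\theta(W)=|w|^2+O(\rho^{n+5})$. By (6.2),
$$\hat\theta(W)=1+O(\rho^n),\tag{7.1}$$
with the corresponding bounds on derivatives.

### Step 2. Variation of the mass

For a smooth complex function $v$ on $M$, put $\Xi_v=vT+iv^\alpha Z_\alpha$. Here $T$ is the Reeb field and $Z_\alpha$ is a $(1,0)$ frame on $M$. By the structure equations, $\Xi_v$ is the unique section of $T^{1,0}Z|_M$ such that $\theta(\Xi_v)=v$ and $\bar\partial_b\Xi_v$ takes values in $T^{1,0}M$. The components of $\bar\partial_b\Xi_v$ are
$$(\mathcal Dv)_{\bar\alpha\bar\beta}=A_{\bar\alpha\bar\beta}\,v+iv_{\bar\alpha\bar\beta}.$$
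By this characterization, the same tensor is given by $\hat{\mathcal D}\hat v$, computed with $\hat\theta$ and $\hat v=G^{2/n}v$.

Suppose that $v=\theta(W)$ near $a$. Then $\Xi_v=W$ there. Extend $\Xi_v$ to a smooth vector field on $Z$ that equals $W$ near $a$, and move $M$ by the flow of its real part. Pulling back gives a family of embeddable CR structures on $M$. They equal $J$ near $a$, where the flow is holomorphic.

The infinitesimal deformation is a fixed nonzero multiple of $\bar\partial_b\Xi_v$. In particular, the contact distribution is stationary to first order. By Gray's theorem, we obtain embeddable structures $J_s$ on the original contact distribution, with the same first derivative and still equal to $J$ near $a$.

For small $|s|$ we have $Y(M,J_s)>0$. So §6 gives $\mathfrak m(J_s)\ge0=\mathfrak m(J_0)$.

Choose $\chi$ supported where $J_s=J$. Then $f_0$ and $\mathcal E$ do not depend on $s$, and $\mathfrak m(J_s)=\int f_0L_s^{-1}f_0-\mathcal E$. On the support of the variation we have $H=G$. Differentiating,
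$$0=-\frac d{ds}\Big|_{0}\mathfrak m(J_s)=\int G\dot LG\,dv=\frac d{ds}\Big|_0\int R_{J_s,\hat\theta}\,dv_{\hat\theta}.$$

For a fixed contact form, the first variation of total Webster curvature under a compactly supported deformation $\mu$ of $J$ is
$$\operatorname{Re}\Big(c\int A^{\bar\alpha\bar\beta}\mu_{\bar\alpha\bar\beta}\,dv\Big),$$
with a constant $c\ne0$ ([ACMY]; see also [Ch, §2.2]). The argument above applies equally to $iv$ and $iW$. Hence
$$\int\hat A^{\bar\alpha\bar\beta}(\hat{\mathcal D}\hat v)_{\bar\alpha\bar\beta}\,dv_{\hat\theta}=0.\tag{7.2}$$

### Step 3. The torsion vanishes

Using a cutoff at scale $r$, choose $\hat v=\hat\theta(W)$ on $\{\rho\le r\}$ and $\hat v=1$ on $M_{2r}$. Then $\hat{\mathcal D}\hat v=0$ on the first set, and $\hat{\mathcal D}\hat v=\hat A$ on the second.

Dilate the annulus $\{r\le\rho\le2r\}$ to unit size. By (6.2) and (7.1), the triple $(J,r^2\hat\theta,\hat v)$ becomes $O(r^n)$-close in every $C^l$ norm to $(J_{\mathbb H},|w|^{-2}\theta_{\mathbb H},1)$. The form $|w|^{-2}\theta_{\mathbb H}$ is torsion-free. So on the annulus
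$$|\hat A|_{\hat\theta}+|\hat{\mathcal D}\hat v|_{\hat\theta}\le Cr^{n+2}.$$
The $\hat\theta$-volume of the annulus is $O(r^{-2n-2})$. Hence (7.2) gives
$$\int_{M_{2r}}|\hat A|^2\,dv_{\hat\theta}\le Cr^2 .$$
Letting $r\to0$, we get $\hat A=0$.

### Step 4. Conclusion

The Reeb field $\hat T$ of $\hat\theta$ is now an infinitesimal CR automorphism of $M\setminus\{a\}$. Infinitesimal CR automorphisms correspond to parallel sections of a smooth linear connection on a vector bundle over $M$ [Ča]. A parallel section on a punctured neighborhood extends smoothly across the puncture, by transport along parallel coordinate lines from a hyperplane that misses it. So $\hat T$ extends smoothly to $M$.

Its contact Hamiltonian is $\theta(\hat T)=G^{-2/n}=O(\rho^4)$. Hence $\hat T=O(\rho^3)$. Since $\rho^2$ is bounded by a multiple of the Riemannian distance to $a$, the ordinary $1$-jet of $\hat T$ vanishes at $a$.

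If $M$ were not the standard sphere, its CR automorphism group would be compact [Sc]. Then $\hat T$ would be a Killing field for some Riemannian metric. A Killing field with vanishing $1$-jet is identically zero, whereas $\hat\theta(\hat T)=1$. So $M$ is the standard sphere. This completes the proof of Theorem B. ∎
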